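# Kinetic Ising System in an Oscillating External Field: Existence of the Dynamic Phase Transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Experiments, mean-field theory and simulations indicate that a ferromagnet in a rapidly oscillating field acquires a nonzero period-averaged magnetization. We prove that this transition occurs in the two-dimensional nearest-neighbor kinetic Ising model with Glauber dynamics and a sinusoidal field. For any amplitude below 2J and low enough temperature, the infinite system has two ordered periodic states at high frequency and a unique periodic state at low frequency. In the ordered phase, the reversal time of a finite system exceeds every power of its size. The proof shows, scale by scale, that a diagonal interface stays thin and follows the stochastic heat equation.

## I. INTRODUCTION

Thin ferromagnetic films in an oscillating field undergo a transition at which the period-averaged magnetization, $Q=(\omega/2\pi)\oint m\,dt$, becomes nonzero [1]. The effect first appeared in mean-field and Monte Carlo studies [2]. In their study of residence times in the square-lattice kinetic Ising model, Sides, Ramos, Rikvold and Novotny [3] saw the distribution of $Q$ turn bimodal at high frequency, and read this as a possible dynamic phase transition. Finite-size scaling [4] and symmetry arguments [5] later placed the transition in the Ising universality class, and the mean-field theory is well developed [6]. To our knowledge, the existence of the ordered phase in this model has not been proved.

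There are two obstacles. The drive breaks detailed balance, so no Gibbs measure is available for a Peierls argument. Toom's theorem and its extensions [7] do not need detailed balance, but they need droplets to shrink at a constant speed. Here symmetry forces a flat interface to have zero mean velocity, and droplets shrink only through curvature. Such motion is understood at zero temperature [8]. Crawford and De Roeck [9], who proved that the uniqueness regime is stable under nonreversible perturbations, identify this slow erosion as the difficulty in the coexistence regime.

Here we prove that the transition exists by controlling curvature-driven motion at all scales. Several tools are adapted from other settings:

- hierarchies of sparse defects [10];
- renormalization toward a diffusive fixed point [11];
- compactness and improvement of flatness [12];
- absorption of errors by a Girsanov shift [13];
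- monotone blocking of influence in one dimension [14].

Section II states the result, and Secs. III and IV set up an induction on scales. Sections V–VIII carry out the inductive step, and Sec. IX completes the proof.

## II. MODEL AND RESULTS

The model is that of Ref. [3]. Spins $\sigma=\pm1$ on the square lattice have energy

$$\mathcal E=-J\sum_{\langle ij\rangle}\sigma_i\sigma_j-H(t)\sum_i\sigma_i,\qquad H(t)=-H_0\sin\omega t,$$

and flip in continuous time at the Glauber rate $1/(1+e^{\beta\Delta\mathcal E})$, where $\beta=1/k_BT$.

**Theorem.** Fix $0<H_0<2J$ and $0<\eta<1/10$. There are $T_0>0$ and $\omega_0<\infty$ such that the following hold for $0<T<T_0$.

1. If $\omega>\omega_0$, the infinite system started from all plus converges to a periodic state with $m(t)\ge1-\eta$ for all $t$. From all minus it converges to one with $m(t)\le-1+\eta$. In these states $Q=\pm Q_0$, with $Q_0\ge1-\eta$.
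2. If $\omega>\omega_0$, consider an $L\times L$ periodic system started from all plus. For every $M$, the probability that its magnetization reaches zero before time $L^M$ tends to zero as $L\to\infty$.
3. There is $\omega_1(T,H_0)>0$ such that for $\omega<\omega_1$ the infinite system has a unique periodic state. It attracts all initial states exponentially fast and has $Q=0$.

## III. INDUCTIVE ESTIMATES

### A. Coupling and interfaces

Give each site two rate-one Poisson processes of marks, *up* and *down*, with independent labels uniform in $[0,1]$. An up mark flips a minus spin, and a down mark flips a plus spin, if its label is below the flip rate. The marks constitute the *noise*. The evolution is increasing in the initial state. It is also increasing in the noise, ordered by adding up marks and deleting down marks.

Influence has *finite speed*: a chain of marks from a given site covers a distance $k\ge Ct$ in time $t$ with probability at most $e^{-ck}$. We therefore work in space-time windows whose size is a fixed power of the current scale, and shrink them when needed.

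Use diagonal coordinates $z=(x,y)$, with $x+y$ even and neighbors $(x\pm1,y\pm1)$. The *backgrounds* $\sigma^{\pm,u}$ start from all $\pm$ at time $u$. The *clean process* $\sigma^{h,u}$ starts at time $u$ with plus spins exactly on $y\le h(x)$. We omit $u$ when it is zero. Define

$$U_t(x)=\max\{y:\sigma^h_t\ne\sigma^-_t\},\qquad V_t(x)=\min\{y:\sigma^h_t\ne\sigma^+_t\},\qquad h_t=\tfrac12(U_t+V_t).$$

At time horizon $s$ these envelopes are truncated to $h(x)\pm s^2$. They are extended to real $x$ as step functions.

### B. The estimates

Set $a=10^{-4}$. Choose positive $\theta\ll a$, then $\varepsilon\ll\theta$, then $\delta\ll\theta\varepsilon$. Put

$$\gamma=\tfrac14+\varepsilon,\qquad \alpha=\tfrac12+4\varepsilon,\qquad R_s=s^{1/2+\delta}.$$

Let $\mathcal H_s$ be the set of functions with $|h(x)-h(x')|\le\varphi_s(|x-x'|)$, where

$$\varphi_s(u)=\min\{u,\ \max(u^\alpha,\ u\,s^{(\alpha-1)(1/2-\delta)})\}.$$

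This is the Lipschitz class of a metric. It is closed under maxima, minima and convolution with probability kernels, and it decreases with $s$. Write $P_t=P^\nu_t=e^{\nu t\partial_x^2}$. For $h\in\mathcal H_s$, $1\le t\le2s$ and $j\ge1$,

$$|\partial^jP_th|\le C s^{3\varepsilon}t^{1/4-j/2},\qquad |P_t^\nu h-P_t^{\nu'}h|\le C|\nu-\nu'|s^{1/4+3\varepsilon}.\tag{1}$$

**Proposition.** For small $T$ and large $\omega$ there are $\nu_s\in[\frac14,1]$ and $\mu_s\in[\frac12,2]$ with the following properties. They hold for every dyadic $s\ge s_0$, every initial phase of the field and all $h,h'\in\mathcal H_s$, with $\nu=\nu_s$.

- **(B)** $\mathbb P[\sigma_0^{\pm,-s}(z)\ne\sigma_0^{\pm,-2s}(z)]\le s^{-100}$.
- **(D)** Except with probability $s^{-100}$, $U_t(0)\le P_th(0)+s^\gamma$ and $V_t(0)\ge P_th(0)-s^\gamma$ for all $t\le s$.
- **(L)** Suppose $h,h'$ and two coupled copies of the noise agree on $|x|\le R_s$. Except with probability $s^{-100}$, the clean processes agree for $x=0$, $|y-h(0)|\le s$, $t\le s$.
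- **(M)** $|\mathbb Eh_s(0)-P_sh(0)|\le s^{1/4-a}$.
- **(V)** $\big|s^{-1}\int_{|x|\le3R_s}\mathrm{Cov}(h_s(0),h_s(x))\,dx-\mu_s\big|\le s^{-0.95a}$.

These control the bulk, the deviations of the interface, locality, the mean and the variance.

*With high probability* (w.h.p.) at scale $s$ means with failure probability at most $s^{-M}$, where $M$ can be prescribed in advance. Polynomial union bounds are then harmless, and the induction needs only finitely many such exponents.

After fixing the exponents, we choose $s_0$, then a scale $r_0$ used in Sec. VI, then the scale $S_*$ at which the induction starts. None of these depends on $T$ or $\omega\ge2\pi$, which are chosen last.

## IV. THE ZERO-TEMPERATURE LIMIT

### A. Start of the induction

In the *limit dynamics*, a spin follows a strict majority of its neighbors at rate one, and a tied spin flips at rate $\frac12$.

Fix a space-time box. With probability tending to one as $T\to0$, no label in it lies within $e^{-2\beta(2J-H_0)}$ of 0 or 1. The flip rate at a tie averages to $\frac12$ over each period. With probability tending to one as $\omega\to\infty$, no two marks in the box fall in the same period. The two dynamics can thus be coupled to make the same moves, at times differing by less than a period. It suffices to prove the Proposition for the limit dynamics with a factor of two to spare. It then holds for the true dynamics below $S_*$.

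In the limit dynamics the backgrounds are constant, so (B) is trivial. A clean state remains a *staircase*, a path with steps $\pm1$ that has plus below it and minus above it. Its corners flip at rate $\frac12$, so its height obeys

$$dh_t=\tfrac12\Delta h_t\,dt+d\mathcal M_t.\tag{2}$$

Here $\Delta$ is the lattice Laplacian. The $\mathcal M(x)$ are orthogonal martingales with jumps of size 2 and variance rate $1-\chi_x\chi_{x+1}$, where $\chi_x,\chi_{x+1}$ are the two steps meeting at $x$. Duhamel's formula and the exponential martingale inequality give (M) and (D) with $\nu=\frac12$.

The steps form a symmetric exclusion process. From any deterministic start, the covariance of two different steps is $O(t^{-1/4})$ [15]. Their means are $O(t^{-1/5})$ for $h\in\mathcal H_s$ and $t\le s$. This gives (V) with $\mu=1$.

By (2), two ordered staircases that initially agree on $|x|\le R_s/20$ have a mean gap at the origin smaller than any power of $s$. The last paragraph of Sec. VIII C turns this into (L), using only (B) and (D).

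### B. Healing of overhangs

**Lemma 1.** Consider the limit dynamics, with $W=s^{0.51}$ and $D(x)=s^{0.26}(1+|x|/\sqrt s)$. Suppose the initial state is plus below $-D$, minus above $D$, and a staircase on $|x|\le W$. Then w.h.p. it is a staircase on $|x|\le3W$ during $[3s/4,s]$. In that region its height varies by at most $r^\gamma$ over distances $\sqrt r$ and times $r$, for $s^{1/4}\le r\le s^{1/2}$.

*Proof.* Let $\bar h$ be the lowest staircase above all plus spins, and $\underline h$ the highest with only plus spins below it. By monotonicity, updating the state and then forming $\bar h$ gives a path no higher than updating $\bar h$ itself. Call the deficit a *loss*, and define losses for $\underline h$ symmetrically. Both paths obey (2), with losses subtracted from $\bar h$ and added to $\underline h$.

The mean of the gap $u=\bar h-\underline h$ is therefore a subsolution of the heat equation. So w.h.p. a stretch where $u=0$ recedes by less than $W/4$ in time $s$. In particular $u_t(0)=0$ throughout.

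Test the equation for $u$ against $\psi=e^{-|x|/W}$. We have $\Delta\psi\le CW^{-2}\psi$ and $\sum\psi u_0\le Cs^{0.78}$, and the martingale has variance at most $CWs$. Hence w.h.p.

$$\text{the total }\psi\text{-weighted loss is at most }s^{0.8}.\tag{3}$$

Let $n=C_1\ln s$. Apply Duhamel's formula to $\bar h_t(x+n)-\bar h_t(x)$ for $t\ge s/4$ and $|x|\le5W$. The initial term is $o(n)$. The martingale has variance at most $Cn$, so it is w.h.p. below $n/3$ if $C_1$ is large. A unit loss at time $t'$ contributes at most $Cn/(1+t-t')$. The same bounds hold for $\underline h$. By (3), at all but $s^{0.81}$ integer times in $[s/4,s/2]$, neither path has a straight run of length $n$.

Suppose that at such a time the two paths split somewhere in $|x|\le4W$. We claim that a loss follows within time $O(\ln s)$ with probability at least $s^{-0.01}$.

Use the original lattice axes $(i,j)$, with plus to the southwest, and put the first site of the gap at the origin. By reflection and spin-flip symmetry we may assume the following. The origin is minus, the quadrant $\{i\ge0,j\ge1\}$ is minus, and row 0 has plus spins to the east, the last within distance $n$.

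Fix a small $b>0$ and a large $k=k(b)$. With probability $c(b)>0$, the sites $(1,0),\dots,(2k,0)$ are made minus, in that order, in unit time with no other moves nearby. If plus spins remain to the east, the state is dominated by the corner $\{i<0\}\cup\{j<0\}$ together with a segment of row 0. These evolve independently while separated.

By (2), the corner's growth stays in $i\le k+bt$ with probability at least $\frac12$. The ends of the segment are independent symmetric random walks until they meet. With probability at least $c\,e^{-Cbn}$, the left walk stays beyond $k+4+bt$ until time $4n/b$ and the right walk ends below $3n$. The segment then disappears without touching the corner.

When the last of the eastern plus spins in row 0 flips, at least two sites leave the region under $\bar h$. This is a loss. Taking $b$ small proves the claim.

If a split were present throughout $[s/4,s/2]$, there would w.h.p. be more than $s^{0.9}$ losses, contradicting (3). So at some time $u=0$ on all of $|x|\le4W$. It then stays zero on $|x|\le3.5W$, where no further losses occur.

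For $t\ge3s/4$ and $|x|\le3W$, the initial and loss terms in Duhamel's formula have slope $O(s^{-0.2})$ and time derivative $O(s^{-0.7})$. The martingale increments are w.h.p. at most $r^{1/4}\ln s$. This gives the last assertion. ∎

## V. EROSION OF DROPLETS

**Lemma 2.** Suppose (B) and (D) hold up to scale $s^{1/2}$. For every $M$, the probability in (B) is at most $s^{-M}$ once $s$ is large.

*Proof.* Take a dyadic $d\approx s^{1/10}$ and let $b_i=\sigma^{+,(i-1)d}_{id}$. A *defect* at index $i$ is a site where $\sigma^{+,(i-2)d}_{id}\ne b_i$. By finite speed, defects more than $Cd$ apart are independent up to a negligible event. By (B), w.h.p. a bounded number of cubes of side $Cd$ covers all defects in the backward cone of $(z,0)$. Here "bounded" allows dependence on $M$.

A *box of size* $\lambda$ has half-width $\lambda d^2$ and half-height $\lambda d^{2\alpha}$. Taking its center as origin, cover it by a lens of minus spins $|y|<f(x)$, where

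$$f(x)=\lambda d^{2\alpha}\max\{-1,\ 3-|x|/(\lambda d^2)\}.$$

This state dominates the clean state of $-f$ and its mirror image. For bounded $\lambda$ and dyadic $s'\approx C\lambda^2d^4$, we have $f\in\mathcal H_{s'}$ and $s'^\gamma\ll d^{2\alpha}$. Unless (D) is violated, the lens process equals its plus background outside $\{|y|\le P_tf(x)+s'^\gamma\}$. This set stays in a box of size $C\lambda$ and is empty at time $s'$.

Let $\sigma=\sigma^{+,-2s}$, and divide time into epochs. An epoch begins at an index $i$ for which $\sigma_{id}=b_i$ outside a bounded family of boxes. Initially the family is empty. Merge and enlarge the boxes until they have a common size and their $C$-fold enlargements are separated. This changes sizes by a bounded factor.

Start a lens around each box at time $(i-1)d$. Barring violations, the lenses do not interact. At time $id$ their joint process equals $b_i$ away from the lenses. On the boxes it equals the process started from all minus, by finite speed. It therefore lies below $\sigma$ from then on.

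End the epoch at the first later index $i'$ with a defect, or by which one of its lenses has violated (D). Until then the plus background of the lenses agrees with the successive $b_j$. At index $i'$, finite speed shows that $\sigma=b_{i'}$ outside the enlarged boxes and the new defects. The next epoch can begin.

The number of epochs ended by defects is bounded. Alternate epochs use disjoint time intervals of noise. Summing over lens positions and epoch endpoints, the probability of $2N$ violations is at most $(s^6d^{-400})^N$. So w.h.p. the number of epochs is bounded.

In each epoch the lenses vanish within time $O(d^4)\ll s$. Hence $\sigma_{id}=b_i$ throughout the cone for some $id\in[-s/2,0]$. At that time $\sigma\le\sigma^{+,-s}\le b_i$, so the two processes in (B) coincide afterwards. The minus case is symmetric. ∎

Now put $d=s^{1/1000}$ and $\ell=s^{1/100}$. Lemma 2 implies that the following hold w.h.p. throughout the window.

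**(a) Forgetting.** Backgrounds of the same sign that were started between $d$ and $2s$ time units earlier coincide. This follows by summing Lemma 2 over scales.

**(b) Majority.** Every vertical segment of length $\ell$ has a plus majority in $\sigma^+$ and a minus majority in $\sigma^-$. Indeed, summing (B) shows that each spin has the right sign with probability at least 0.9 for small $T$. By (a), the range of dependence is $Cd$, and Hoeffding's inequality applies. In particular $V_t\le U_t+2\ell$.

**(c) Restart.** Suppose $U_u\le g$ with $g$ 1-Lipschitz. Then $U_t\le g+\ell$ during $[u,u+d]$, and $\sigma^h_t\le\sigma^{g+\ell,u}_t$ afterwards. The symmetric statement holds for $V$.

To see this, compare at time $u+d$. Above $g+\ell/2$, finite speed and (a) give $\sigma^h=\sigma^{-}=\sigma^{-,u}$. Below it, $\sigma^{g+\ell,u}=\sigma^{+,u}$.

**(d) Improved tails.** If (D) holds at scale $s$, then for $h\in\mathcal H_s$ and $t\le2s$,

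$$|U_t-P_th|,\ |V_t-P_th|\le s^\gamma\ln^2s.\tag{4}$$

For the upper bound, restart by (c) at time $s$ and at the first integer time after each violation of (D). The $j$th restart, at time $u$, is from $P_uh+j(s^\gamma+3\ell)\in\mathcal H_s$. Each uses fresh noise, so w.h.p. there are fewer than $\ln s$ of them. The lower bound is symmetric, and (b) makes both bounds two-sided.

## VI. WIDTH OF THE INTERFACE

**Lemma 3.** Suppose (B) and (D) hold below scale $S$. Let $h\in\mathcal H_{S/2}$ and $\ell=S^{1/100}$. Then w.h.p. $|U_t-V_t|\le\ell$ for $t\le S$. Moreover, if $S^{1/2}\le\tau\le\min(t,S^{1-2\delta})$, both envelopes lie within $\ell$ of a function in $\mathcal H_\tau$.

We first show that the interface stays regular along a slow path that avoids rare events. We then construct such paths.

### A. Regularity along a path

Let $K$ be a large power of 2 and $r_0$ a large power of $K$. Consider the scales $r=r_0,Kr_0,\dots,r_*$, with $r_*\asymp S^{1-2\delta}$. Put

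$$\Omega_t(r)=\Big[r^\gamma+r^{\alpha/2}\min\{1,\ r/\min(t,r_*)\}^{1/10}\Big]\ln^3r .$$

Call $(x_0,t_0)$ *$r$-flat* if, for some constant $c$,

$$|U_t(x)-c|,\ |V_t(x)-c|\le\Omega_{t_0}(r)\big(1+|x-x_0|/\sqrt r\big)\tag{5}$$

for $\max(0,t_0-r)\le t\le t_0$. By (4), w.h.p. every point is $r_*$-flat.

We use Lemma 1 with $s=r_0^4$. Call a point *pinned* if it is flat at all scales and the interface is a staircase in the columns within $2W$ of it.

Enumerate the continuous piecewise linear functions with finitely many pieces and rational data as $\phi_1,\phi_2,\dots$. For an integer point $p=(x,y,t)$ define two kinds of event.

- $E_r(p)$: in the cube of radius $r^2$ about $p$, finite speed, (a) and (b) hold at scale $r$. Also (4) holds at scale $r$ for all integer starting times and all functions in $\mathcal H_r$ of the form $c+A\phi_j((\cdot-x)/\sqrt r)$, with integers $|c-y|,|A|,j\le r$.
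- $E_*(p)$: in the cube of radius $r_0^8$, the dynamics follows the limit dynamics, and Lemma 1 does not fail when centered at $(x,y)$ and applied to the actual state at time $t-r_0^4$. For $t\le r_0^4$ we ask instead that the martingale in (2) obey the increment bound in that lemma's proof.

By Sec. V, $E_r$ holds w.h.p. at scale $r$. By Sec. IV, $E_*$ holds w.h.p. at scale $r_0$, whatever the state at its start, if $T$ is small and $\omega$ large.

Consider an integer path with

$$|x(t)-x(t')|\le C(1+|t-t'|^{1/4}),\tag{6}$$

and let $p(t)=(x(t),y,t)$, where $y$ is the interface height at the preceding point of the path. At time zero we use $h$.

**Claim.** If all earlier points are pinned and all the events hold at $p(t_0)$, then $(x(t_0),t_0)$ is pinned.

*Proof.* We show that $r$-flatness implies $r/K$-flatness for $r\ge r_0^2$. Property (a) at all scales from $r$ upward identifies the original backgrounds with recently started ones near $p(t_0)$. Hence (c) and (4) let us compare the actual interface with the test functions at scale $r$, with error $o(\Omega_{t_0}(r))$.

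If $t_0\le2r$, compare from time zero. The initial profile varies by at most $Cr^{\alpha/2}(1+|x-x(t_0)|/\sqrt r)$, and $r^{\alpha/2}=o(\Omega_{t_0}(r/K))$. The implication follows.

If $t_0>2r$, suppose it fails along a sequence with $r_0\to\infty$. Center at the point, and rescale space by $\sqrt r$, time by $r$ and height by $\Omega_{t_0}(r)$. Pass to a subsequence along which $\nu_r$ converges. Let $\bar U$ be the upper limit of the rescaled $U$, taken also over converging points, and let $\underline V$ be the corresponding lower limit of $V$. They grow at most linearly, and $\underline V\le\bar U$ by (b).

Approximating by the $\phi_j$ from above and below gives, for $-1<t<t'\le0$,

$$\bar U_{t'}\le P_{t'-t}\bar U_t,\qquad \underline V_{t'}\ge P_{t'-t}\underline V_t.\tag{7}$$

By (6), the path converges to the line $x=0$. Its earlier points are flat at every scale $\kappa r$, with rescaled amplitude at most $C\kappa^{1/4}$. Letting $\kappa\to0$ gives $\bar U=\underline V$ on that line for $t<0$.

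Thus $\bar U-\underline V$ is a subsolution of the heat equation that vanishes on a line. The maximum principle on each half-line gives $\bar U-\underline V\le C|x|$ for $t\ge-\frac12$.

Let $w_j$ solve the heat equation from $\bar U$ at time $-4^{-j}$. By (7),

$$w_j-C(|x|+2^{-j})\le\underline V\le\bar U\le w_j.$$

Interior estimates bound the gradient of $w_{j+1}-w_j$ by $C$, and its time derivative by $C2^j$, in the backward parabolic cylinder of radius $2^{-j-2}$. Summing over $j$, both envelopes lie within $Cj2^{-j}$ of one constant in the cylinder of radius $2^{-j}$.

Since $\Omega_{t_0}(r/K)\ge K^{-2/5}\Omega_{t_0}(r)$, this gives (5) at scale $r/K$ with room to spare, once $K$ is large. For $|x-x(t_0)|\ge\sqrt r$, the required bound follows directly from $r$-flatness. This is a contradiction.

The scales below $r_0^2$ and the staircase property follow from $E_*$. Its premise holds because the point at time $t_0-r_0^4$ is pinned. For $t_0\le r_0^4$ they follow from (2) and the regularity of $h$. In either case, (5) at distances beyond $W$ follows from flatness at larger scales. ∎

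### B. Construction of the paths

Let $\Lambda_0=r_0^{12}$ and $\Lambda_{k+1}=\Lambda_k^{10}$. A point $p$ is *0-bad* if $E_*(p)$, or some $E_r(p)$ with $r^2\le\Lambda_0$, fails. It is *$(k+1)$-bad* if either of the following holds:

- some $E_r(p)$ with $\Lambda_k<r^2\le\Lambda_{k+1}$ fails;
- within distance $\Lambda_{k+1}$ there are twenty $k$-bad points, mutually more than $10\Lambda_k$ apart.

Unwinding this definition exhibits a family of elementary failures in disjoint cubes. Their probability bounds multiply, even though $E_*$ depends on the state. Indeed, the noise of the event that starts last affects none of the others, so the events can be removed one at a time. The resulting bounds $q_k$ on being $k$-bad satisfy

$$q_{k+1}\le\tfrac12\Lambda_{k+1}^{-M}+(C\Lambda_{k+1}^3q_k)^{20}.$$

For any prescribed $M\ge100$ and large $r_0$, this gives $q_k\le\Lambda_k^{-M}$. So w.h.p. the window has no $k$-bad points with $\Lambda_k>S^{1/1000}$.

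Fix a column $x_0$. We set $x(t)=x_0+\sum_kx_k(t)$, rounded to an integer, where the sum runs over the remaining levels and $0\le x_k\le10^3\Lambda_k$. Each offset is planned from time to time.

At a planning time for level $k$, the current point is not $(k+1)$-bad. The $k$-bad points within distance $\Lambda_{k+1}$ are therefore covered by twenty cubes of radius $10\Lambda_k$. Choose a target for $x_k$ that keeps the path at horizontal distance $\Lambda_k$ from these cubes. Choose the next planning time between $\Lambda_{k+1}/4$ and $\Lambda_{k+1}/2$ later, at the start of an interval of length $\Lambda_k^4$ that meets no cube's time span.

The offset moves linearly to its target during the free interval reserved by the previous plan, and is then held fixed. At time zero the offsets are set directly, from the highest level down.

During one plan, the higher offsets move by less than one, and the lower offsets total $O(\Lambda_{k-1})$. By (5), the height changes by $o(\Lambda_{k+1})$. Thus the path avoids $k$-bad points at every level. It satisfies (6), because $\sum_k\Lambda_k\min(1,u/\Lambda_k^4)\le Cu^{1/4}$. Induction in time with the Claim shows that all its points are pinned.

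At every integer time, each column is therefore within $CS^{1/1000}$ of a pinned point. Flatness at $r\approx S^{1/100}$ gives $|U_t-V_t|\le\ell/4$. For $t\ge\tau$ and $S^{1/100}\le r\le\tau^{1-2\delta}$, we have $\Omega_t(r)=o(r^{\alpha/2})$. Hence

$$|h_t(x)-h_t(x')|\le\varphi_\tau(|x-x'|)+\ell/4.$$

The function $\inf_{x'}[h_t(x')+\varphi_\tau(|x-x'|)]$, with $x'$ in the window, is the required member of $\mathcal H_\tau$. This proves Lemma 3. ∎

## VII. GAUSSIAN APPROXIMATION

Define dyadic scales by $s_{k+1}\approx s_k^{1+\theta}$, and take $S_*$ among them. The coefficients $\nu_s,\mu_s$ will be constant on each interval $[s_k,s_{k+1})$. Their jumps to the next interval will be at most $s_k^{-a+\theta}$ and $s_k^{-0.95a}$, respectively. These bounds are summable, so the coefficients stay near $\frac12$ and 1.

Fix a dyadic $S\in[s_{k+1},s_{k+2})$ with $S\ge S_*$, and assume the Proposition below $S$. Put

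$$s=s_k,\qquad n=S/s,\qquad \nu=\nu_s,\qquad \mu=\mu_s,\qquad e=s^{1/4-a}.$$

Then $S^{\theta/2}\le n\le S^{3\theta}$. By (1), (M) and (V) hold with these $\nu,\mu$ at every $\tau\le s$, at the cost of a factor $\tau^{C\theta}$. We write $X\lesssim X'$ for $X\le S^{C\varepsilon}X'$, with $C$ absolute. In this section $h\in\mathcal H_{S/2}$.

### A. One time step

For a functional $F$, write $F[g](x)=F(g(x+\cdot))$.

**Lemma 4.** For dyadic $\tau\in[S^{0.9},s]$ and multiples $t<S$ of $\tau$,

$$h_{t+\tau}=P_\tau h_t+F_\tau[h_t]+N_t+\rho_t,\tag{8}$$

with the following properties. The conditional statements hold for a set of pasts of high probability.

1. $F_\tau(g)$ depends only on $g$ in $[-4R_\tau,4R_\tau]$, modulo constants. It is $C$-Lipschitz in the supremum norm, odd in $g$, and invariant under $x\to-x$. Also $|F_\tau|\le\tau^{1/4-a+C\theta}$ and $|F_s|\le e$.
2. Given the past, $N_t$ is centered, has range of dependence $2R_\tau$, and is bounded by $C\tau^\gamma\ln^2\tau$.
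3. Given the past, $\int\mathrm{Cov}(N_t(x),N_t(x'))\,dx'=\mu\tau[1+O(\tau^{-0.95a+C\theta})]$. For $\tau=s$ it equals $s(\mu+G[h_t](x))+O(s^{0.8})$. Here $G$ is local in the same sense as $F_s$, is bounded by $s^{-0.95a}$, and has Lipschitz constant $\lesssim s^{-1/4}$.
4. The conditional mean of $\sup_{|x|\le S^{0.51}}|\rho_t|$ is at most $S^{1/5}$, and w.h.p. $|\rho_t|\le C\tau^\gamma\ln^2\tau$.

*Proof.* Write $g_\tau$ for the profile of the clean process from $g\in\mathcal H_\tau$. If $|g-g'|\le c$, both processes lie between those from $g\pm c$. Vertical translation invariance gives

$$\mathbb E|g_\tau(x)-g'_\tau(x)|\le2c+C.\tag{9}$$

By (L), it suffices that $|g-g'|\le c$ within $R_\tau$ of $x$, since $g'$ can be clipped to $[g-c,g+c]$ without leaving the class.

Consequently $\mathbb Eg_\tau(0)-P_\tau g(0)$ is local and Lipschitz up to an additive constant. A restart after a fraction of a period shows that it depends on the initial phase only by $O(\ell)$.

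The dynamics is invariant under $x\to-x$. It is also invariant under $y\to-y$ combined with a spin flip and a half-period shift, which replaces $g$ by $-g$. So the functional has both stated symmetries up to $O(\ell)$. Extend it to all functions by the Lipschitz extension formula, symmetrize it, and clip it at the bound from (M). This defines $F_\tau$.

The covariance in (V) is treated in the same way, using (9) and (4). This defines $G$.

By Lemma 3, the envelopes at time $t$ are within $\ell$ of some $g\in\mathcal H_\tau$ determined by the past. Start a clean process from $g$ at time $t$, and clip $g_\tau(x)-P_\tau g(x)$ at twice the bound (4). Take its conditional mean given the past and the noise within $R_\tau$ of column $x$. Center the result to obtain $N_t(x)$. By (L), it differs negligibly from $g_\tau(x)-\mathbb Eg_\tau(x)$. On exceptional pasts put $N_t=0$. This proves properties 2 and 3.

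By (c), both $h_{t+\tau}$ and $g_\tau$ lie between the profiles started from $g\pm2\ell$. Their difference thus has mean absolute value $O(\ell)$ at each point. By Lemma 3, each varies by $O(S^{\alpha/3})$ over a distance $S^{1/3}$. Summing over a grid of that spacing bounds the mean supremum by $C(S^{\alpha/3}+S^{0.51-1/3}\ell)\ll S^{1/5}$. The last bound in property 4 follows from (4). ∎

We will use the following form of the Azuma–Hoeffding inequality. Let the fields $\zeta_i$ be conditionally centered, bounded by $\zeta$, and of range $CR_\tau$. Splitting space into odd and even blocks gives, w.h.p., for deterministic kernels $k_i$,

$$\Big|\sum_i\int k_i\zeta_i\,dx\Big|\le C\zeta\Big(R_\tau\sum_i\|k_i\|_2^2\Big)^{1/2}\ln S.\tag{10}$$

For heat kernels over $q$ steps of length $\tau$, the right side is at most $\zeta q^{1/4}S^{\delta}$.

### B. Comparison with the stochastic heat equation

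Let $Y$ solve $dY=\nu\,\partial_x^2Y\,dt+\sqrt\mu\,d\mathcal W$ with $Y_0=0$, where $\mathcal W$ is space-time white noise.

**Lemma 5.** On an enlarged probability space the following hold for $|x|\le2R_S$.

1. With probability tending to one, $h_t-P_th-Y_t=o(S^{1/4})$ uniformly in $t\le S$.
2. For each multiple $t\le S$ of $s$, there is a field $\tilde Y_t$ within total variation $S^{-a/8}$ of $Y_t$ such that $|h_t-P_th-\tilde Y_t|\le S^{1/4-9a/8}$, except with probability $S^{-a/8}$.

The accuracy in part 2 is finer than the error allowed in (M). This gain closes the induction.

*Proof.* Take dyadic $\tau_0\approx S^{0.99}$ and $\tau_1\approx S^{1-a}$. Set $t_j=j\tau_1$ and $e_1=S^{-0.9a}\tau_1^{1/4}$. We first show that, except with probability $S^{-0.01}$,

$$h_{t_{j+1}}=P_{\tau_1}h_{t_j}+\sqrt\mu\int_{t_j}^{t_{j+1}}P_{t_{j+1}-u}\,d\mathcal W_u+\zeta_j,\qquad|\zeta_j|\le e_1,\tag{11}$$

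for all $j$ and $|x|\le S^{1/2+2\delta}$. Iterate (8) with step $\tau_0$. There are three kinds of term.

*Remainders.* The $\rho$ terms at all dyadic scales between $\tau_0$ and $\tau_1$ have total mean size $O(S^{0.21})$. Their sum is below $S^{0.23}\ll e_1$, except with probability $O(S^{-0.02})$.

*Mean terms.* Compute the conditional mean of $h_{t+2\tau}$ in one step and in two steps. Up to remainders, this gives

$$P_\tau F_\tau[h_t]+F_\tau[h_{t+\tau}]=F_{2\tau}[h_t]+B_t,$$

where $B_t$ is $F_\tau[P_\tau h_t+F_\tau[h_t]+N_t]$ minus its conditional mean. This field is centered, has range $CR_\tau$, and is bounded by $2\sup|F_\tau|$.

Use the identity to double the step repeatedly, from $\tau_0$ to $\tau_1$. By (10), the $B$ terms at scale $\tau$ contribute at most $S^{C\theta}\tau^{-a}\tau_1^{1/4}$. The single remaining term $F_{\tau_1}$ obeys the same bound. The total is much smaller than $e_1$.

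*Noise terms.* Divide each time step into cells of width $b=S^{1/2-3a}$, separated by corridors of width $2R_{\tau_0}$. Let $X$ be the integral of $N_t$ over a cell. Given the past, these integrals are independent, with variance $\mu\tau_0b\,[1+O(S^{-0.93a})]$.

For a sum of 1-dependent terms, the Kolmogorov distance to the normal law is at most a constant times the sum of the normalized third absolute moments [16]. Here this is at most $S^{-23a}$. The normalized fourth moment is $\lesssim1$, so the quantile coupling to a normal variable of equal variance has relative $L^2$ error at most $S^{-5a}$.

After rescaling, we obtain normal variables $Z$ of variance $\mu\tau_0b$, with relative $L^2$ error $O(S^{-0.93a})$. They are independent of each other and of the past. Complete them to a white noise $\sqrt\mu\,\mathcal W$ having these cell integrals.

Now compare the two heat convolutions.

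- Time lags below $b^2$ contribute $\lesssim\sqrt b$ to each.
- For larger lags, replace the kernel by a constant on each cell. The squared $L^2$ error is at most $Cb^2\int_{b^2}^\infty u^{-3/2}du\le Cb$, so by (10) this also costs $\lesssim\sqrt b$.
- The corridors cost $\lesssim(R_{\tau_0}/b)^{1/2}\tau_1^{1/4}$.
- The weighted sum of the $X-Z$ is a martingale with conditional variance at most $CS^{-1.86a}\tau_1^{1/2}$. Its individual terms are $\lesssim\sqrt{\tau_0/b}$ in every fixed $L^p$. Rosenthal's inequality makes it $o(e_1)$ w.h.p.

All four errors are $o(e_1)$, which proves (11).

Summing (11) gives part 1 at the times $t_j$, since $(S/\tau_1)e_1=O(S^{1/4-0.15a})$. Intermediate times follow from Lemma 3, (c) and (4) at scale $\tau_1$.

For part 2 we absorb each error into the noise of the next interval. Clip $\zeta_j$ at $e_1$, and set it to zero outside $|x|\le S^{1/2+2\delta}$. On $[t_{j+1},t_{j+2}]$ define

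$$d\tilde{\mathcal W}_u=d\mathcal W_u+\frac{P_{u-t_{j+1}}\zeta_j}{\sqrt\mu\,\tau_1}\,du.$$

The drift is adapted, and its effect at time $t_{j+2}$ is exactly $P_{\tau_1}\zeta_j$. If $\tilde Y$ is driven by $\tilde{\mathcal W}$, then

$$h_{t_j}=P_{t_j}h+\tilde Y_{t_j}+\zeta_{j-1}+O(1)\qquad\text{for }|x|\le2R_S.$$

Only the last error remains. By Girsanov's theorem, the relative entropy of $\tilde{\mathcal W}$ with respect to white noise is at most

$$C\,\frac S{\tau_1}\,S^{1/2+2\delta}\,\frac{e_1^2}{\tau_1}\le S^{-0.29a}.$$

Pinsker's inequality and $e_1=O(S^{1/4-1.15a})$ finish the proof. ∎

## VIII. RENORMALIZATION

Lemma 2 gives (B) at scale $S$. We now prove the other four estimates for $h\in\mathcal H_S$.

### A. The mean

Let $\Phi_t(g)=\mathbb EF_s(g+Y_t)$, and let $t=is$ with $1\le i<n$. Part 2 of Lemma 5 and $\theta\ll a$ give, for $|x|\le R_S$,

$$\big|\mathbb EF_s[h_t](x)-\Phi_t[P_th](x)\big|\le e/n^2.\tag{12}$$

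Write $\|g\|$ for the $L^2$ norm of $g'$ on $[-4R_s,4R_s]$. The field $Y_t$ has spectral density $\mu(1-e^{-2\nu k^2t})/(2\nu k^2)$, whose reciprocal is at most $C(k^2+1/t)$. We may subtract a constant from $g$ and taper it outside the window. Its Cameron–Martin norm is then $\lesssim\|g\|$. The Cameron–Martin formula shows that the first two derivatives of $\Phi_t$, in the norm $\|\cdot\|$, are $\lesssim e$ everywhere.

The key fact is that

$$\Phi_t(g)=0\quad\text{for every affine }g.\tag{13}$$

Indeed, the map $g(x)\mapsto-g(-x)$ reverses the sign of $F_s$. It fixes linear functions and preserves the law of $Y_t$.

Expand $P_th$ about $x$ into its affine part, its quadratic part and a remainder. By (1), their norms are $\lesssim i^{-1/4}$, $i^{-3/4}$ and $i^{-5/4}$. Taylor's formula and (13) give

$$\big|\Phi_t[P_th]-c_t\,\partial^2P_th\big|\lesssim e/i,\qquad c_t=D\Phi_t(0)\,[x^2/2],\qquad|c_t|\lesssim s^{1-a}.\tag{14}$$

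For $t'>t$, the field $Y_{t'}$ is distributed as $Y_t+P_tY'_{t'-t}$, with $Y'$ independent. The added field has mean norm $\lesssim i^{-1/4}$, uniformly in $t'$. Hence $c_t$ converges to a limit $c$, with $|c_t-c|\lesssim s^{1-a}i^{-1/4}$. We may therefore replace $c_t$ by $c$ in (14).

Iterate (8) $n$ times and take means. Bound the first step directly by $e$, and use (12) and (14) for the others. This gives

$$\big|\mathbb Eh_S(0)-P_Sh(0)-nc\,\partial^2P_{S-s}h(0)\big|\lesssim e\Big(1+\sum_{i<n}i^{-1}\Big)\lesssim e.$$

Define $\nu_S=\nu+c/s$, which depends only on $k$ and obeys the required bound on its jump. Taylor expansion in $\nu$, together with (1), absorbs the third term into the heat semigroup at a cost $\lesssim e$. The total error is at most $S^{C\varepsilon}e$. Since $\varepsilon\ll\theta$, this is below $n^{1/4-a}e=S^{1/4-a}$. This proves (M).

### B. The variance and the deviations

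By (8),

$$h_S=P_Sh+\sum_{i<n}P_{S-(i+1)s}N_{is}+\mathcal R,$$

where $\mathcal R$ has pointwise $L^2$ norm $O(ne)$. By (10), the sum has $L^2$ norm $\lesssim S^{1/4}$. Terms involving $\mathcal R$ therefore contribute $\lesssim nS^{-a}$ to (V).

The terms of the sum are orthogonal, and the heat kernel has unit mass. By Lemma 4, their contribution to (V) is, up to a negligible error,

$$\mu+\frac1n\sum_{i<n}P_{S-(i+1)s}\,\mathbb EG[h_{is}](0).$$

Apply Lemma 5 and the first-derivative bound above to $G$. There is a constant $G_\infty$, with $|G_\infty|\le s^{-0.95a}$, such that

$$|\mathbb EG[h_{is}]-G_\infty|\lesssim s^{-0.95a}(1+i)^{-1/4}.$$

Put $\mu_S=\mu+G_\infty$. The error is $\lesssim n^{-1/4}s^{-0.95a}+nS^{-a}$, which is below $S^{-0.95a}$. This proves (V).

For (D), iterate (8) to any multiple of $s$. The $F$ terms total at most $ne\ll S^\gamma$. By (10), the $N$ terms are w.h.p. at most $s^\gamma n^{1/4}S^{2\delta}\ll S^\gamma$, because $\delta\ll\theta\varepsilon$. Property 4 and Freedman's inequality bound the $\rho$ terms by $s^\gamma\ln^4S$ w.h.p.

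Lemma 3, (c) and (4) at scale $s$ cover the intermediate times and both envelopes. By (1), replacing $\nu$ by $\nu_S$ is harmless. This proves (D).

### C. Locality

Let $w=S^{1/2+\delta/4}$. For a set $I$ consisting of one or two intervals, define the *barriers* $h_I^\pm$ as the largest and smallest members of $\mathcal H_{S/2}$ that equal $h$ on $I$. Since $h\in\mathcal H_S$, they differ from $h$ by more than $S^{\alpha/2}$ at distance $w$ or more from $I$.

*Shielding.* Suppose $f\in\mathcal H_{S/2}$ equals $h$ within $3w$ of $I$, and its noise agrees there with that of the barriers. Then w.h.p.

$$\sigma^{h_I^-}\le\sigma^f\le\sigma^{h_I^+}\quad\text{over }I,\text{ for }t\le S.\tag{15}$$

On the columns at distance $2w$ from $I$, the interfaces are separated by (4). The backgrounds agree there by (a) and finite speed. So the states are ordered on those columns, and hence between them.

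Let $q(\lambda)$ be the largest probability that the two barriers for $[-\lambda,\lambda]$, run with common noise, differ at a given site of column 0 at a given time $t\le S$. Let $K'$ be a large power of 2, and put $N=\lfloor S^{\delta/4}\rfloor$. We show, for $w\le\lambda\le R_S/10$, that

$$q(\lambda')\le S^{-\delta/10}q(\lambda)+S^{-98},\qquad\lambda'=\lambda+10(N+1)w+R_{S/K'}.\tag{16}$$

For $1\le j\le N$, set $x_j=\lambda+10jw$ and $I_j=\{||x|-x_j|\le w\}$. Take independent noises $\xi_0,\dots,\xi_N$. Build a noise $\xi$ equal to $\xi_0$ on $|x|\le\lambda+3w$, equal to $\xi_j$ within $3w$ of $I_j$, and independent elsewhere. Run the barriers for $[-\lambda',\lambda']$ with $\xi$, and call them the *outer pair*. Run the barriers for $I_j$ with $\xi_j$, and those for $[-\lambda,\lambda]$ with $\xi_0$.

Define two events for $\xi_j$. Each is required on both columns $\pm x_j$ and for all $t\in[S/K',S]$.

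- $A_j$: the lower barrier has a plus majority on the segment of length $\ell$ at height $P_th+S^{1/4}$.
- $A_j'$: the upper barrier has a minus majority on the segment of length $\ell$ at height $P_th-S^{1/4}$.

The Gaussian field $S^{-1/4}Y$ has positive probability of staying above 3 on both columns during these times, and likewise below $-3$. By Lemma 3, part 1 of Lemma 5 and (b), both events have probability at least some $p=p(K')>0$.

The event $A_j$ is increasing in the noise, and $A_j'$ is decreasing. By the Harris–FKG inequality and Strassen's theorem, the two conditioned noises can be coupled so that the one in $A_j$ is the larger. We may thus sample $\xi_j$ as follows. With probability $p$, draw such an ordered pair and choose one member by a fair coin. Otherwise draw from the residual law. W.h.p. there are at least $pN/2$ coins.

Call an outcome *regular* if Lemma 3, (a), (b) and (15) hold for all these processes, and the outer pair agrees on $|x|\le x_N$ up to time $S/K'$. By (L) at scale $S/K'$, irregular outcomes have probability at most $S^{-98}/2$.

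Compare two regular outcomes $\xi\le\xi'$ that differ only in their coins, including coin $j$. On the columns $\pm x_j$ and after time $S/K'$, the upper barrier under $\xi_j$ has its interface below that of the lower barrier under $\xi_j'$. Their backgrounds are ordered, so their states are ordered.

By (15), on these columns the upper outer process under $\xi$ lies below the lower outer process under $\xi'$. Up to time $S/K'$ the same order holds between the columns, by regularity and monotonicity. It therefore holds between them at all times. In particular, the outer pair cannot disagree at the given site and time in both outcomes.

The regular outcomes with a disagreement thus form an antichain in the coins. By Sperner's theorem their conditional probability is at most $C(pN)^{-1/2}$. By (15), a disagreement also requires one between the barriers for $[-\lambda,\lambda]$, and that event depends only on $\xi_0$. This proves (16).

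Iterate (16) $\lceil1000/\delta\rceil$ times from $\lambda=w$. For large $K'$ the final $\lambda$ is at most $R_S/20$, and $q(\lambda)\le S^{-97}$.

A disagreement at a site lasts for unit time with probability at least $e^{-2}$. A union bound, with (4) for distant sites, shows that the barriers agree on their entire central column up to time $S$, except with probability $S^{-90}$. Place such barrier pairs at $\pm R_S/4$ and $\pm R_S/2$. Drive each with the given noise nearby and independent noise elsewhere, so that the four pairs are independent. Except with probability $2S^{-180}$, a pair on each side agrees on its central column. By (15), the two processes in (L) then agree on these two columns, and hence between them. This proves (L) and completes the Proposition. ∎

## IX. THE DYNAMIC PHASES

*High frequency.* As $u\to-\infty$, the process $\sigma^{+,u}$ decreases to a limit whose law is periodic and translation invariant. Summing (B) gives, for any dyadic $s\ge s_0$,

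$$\mathbb P[\sigma_t^{+,-\infty}(z)=-1]\le\mathbb P[\sigma_t^{+,t-s}(z)=-1]+2s^{-100}.$$

Choose $s$ large and then $T$ small, so that the right side is at most $\eta/2$. A spin flip and a half-period shift give the second state. This proves part 1.

*Reversal times.* Take a dyadic $d\approx\sqrt L$, and define defects as in Lemma 2. They are local events, and by that lemma their probability is smaller than any power of $L$. With probability tending to one, none occurs on the torus before time $L^M$.

The system then always coincides with one started from all plus at most $2d$ time units earlier. That state has mean magnetization at least $1-\eta-o(1)$ and, by finite speed, range of dependence $Cd$. Hoeffding's inequality and a union bound over a fine time grid keep its magnetization positive. This proves part 2.

*Low frequency.* Let $\kappa(t)=\mathbb P[\sigma_t^+(z)\ne\sigma_t^-(z)]$. Let $\mathcal C$ be the set of sites at time $t$ joined to $(z,t+u)$ by chains of marks. Let $E$ be the event that $\sigma^{+,t}$ and $\sigma^{-,t}$ differ at $(z,t+u)$. Both are independent of the past, so

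$$\kappa(t+u)\le\kappa(t)\,\mathbb E\big[|\mathcal C|\,1_E\big]\le C(1+u)^2\,\mathbb P(E)^{1/2}\,\kappa(t).\tag{17}$$

In a constant nonzero field, two-dimensional Glauber dynamics converges exponentially, uniformly in the initial state [17]. That is, $\mathbb P(E)\le Ce^{-cu}$. For some $u_0$, the factor in (17) is therefore at most $\frac14$ when $H\equiv H_0$. By continuity it is at most $\frac12$ whenever $H$ stays close enough to $H_0$.

This is the case during a fixed fraction of each period. Using (17) once more for the rest of the period, one period multiplies $\kappa$ by at most $C\omega^{-2}2^{-c/\omega}$. This is less than one for small $\omega$. All processes lie between $\sigma^-$ and $\sigma^+$, so the periodic state is unique and attracts exponentially. Uniqueness and symmetry give $m(t+\pi/\omega)=-m(t)$, and hence $Q=0$. This proves part 3. ∎

## X. SUMMARY

The square-lattice kinetic Ising model in a sinusoidal field has a dynamic phase transition in the thermodynamic limit, for every amplitude below $2J$ and all sufficiently low temperatures. It is ordered at high frequency, with reversal times that exceed every power of the system size, and disordered at low frequency.

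Order survives the loss of detailed balance because the half-period symmetry removes any net velocity of the interface. The remaining effects of the drive change its diffusion constant and noise strength by amounts that are summable over scales.

The proof does not give useful numerical values of $T_0$ and $\omega_0$, so it does not reach the temperature $0.8T_c$ simulated in Ref. [3]. It also leaves open whether a single critical frequency separates the two phases, and what the critical exponents are.
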